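# Bers compactifications and deformation spaces of hyperbolic 3-manifolds are not locally connected

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two conjectures of Bromberg. The space $AH(M)$ is not locally connected for any compact orientable hyperbolizable 3-manifold $M$ with a boundary component of genus at least two. The closure of any Bers slice of complex dimension at least two is not locally connected, and the points of failure are dense in the Bers boundary. The proof uses two disjoint curves that differ by a pair of opposite twists. The loci where these curves are elliptic cross each other and fence in a Kleinian group.

## 1. Introduction

Let $M$ be a compact orientable hyperbolizable 3-manifold with non-abelian fundamental group. Let $AH(M)$ be the space of conjugacy classes of discrete faithful representations $\pi_1M\to \mathrm{PSL}_2\mathbb C$, with the algebraic topology. A subset $B$ *self-bumps* at $\sigma\in\overline B$ if every sufficiently small neighbourhood of $\sigma$ meets $B$ in a disconnected set.

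### Previous results

- Anderson and Canary [AC] found that components of the interior of $AH(M)$ can have intersecting closures.
- McMullen [Mc2] showed that quasi-Fuchsian space self-bumps. Bromberg and Holt [BH] proved self-bumping whenever $M$ contains a primitive essential annulus.
- Bromberg [Br] proved that the space of punctured-torus groups is not locally connected. Magid extended this to a family of relative deformation spaces [Ma1], and to $AH(S\times I)$ for closed $S$ [Ma2].
- In the other direction, the closure of a punctured-torus Bers slice is a closed disc (Minsky [Mi]). If $\partial M$ is incompressible, $AH(M)$ is locally connected at minimally parabolic points and at quasiconformally rigid points [BBCM, BBCLM].

Bromberg conjectured that local connectivity fails for every $M$ with a non-toroidal boundary component, and for the closure of every Bers slice of dimension at least two. See [Br, §5], [Ca, §10] and [BBCLM, §1].

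The earlier negative results use the wrapping construction of [AC], which needs an essential annulus and cannot be performed within a Bers slice. To my knowledge, neither self-bumping nor failure of local connectivity was known for any Bers slice or any acylindrical manifold.

### New results

For a surface $S$ of genus $g$ with $p$ punctures, put $\xi(S)=3g-3+p$.

**Theorem A.** *Let $M$ be a compact orientable hyperbolizable 3-manifold with a boundary component of genus at least two. Then $AH(M)$ is not locally connected. Every component of its interior self-bumps, and neither the closure nor the boundary of that component is locally connected.*

The boundary of $M$ may be compressible and may contain tori. In particular, Thurston's conjectural picture of $AH(M)$ as a closed ball for acylindrical $M$ (see [AL, §1.1]) fails for every such $M$.

**Theorem B.** *Let $S$ be an orientable surface of finite type with $\xi(S)\ge2$, and let $B_X$ be any Bers slice of $S$. There is a dense set of points of $\partial B_X$ at which $B_X$ self-bumps and at which neither $\overline{B_X}$ nor $\partial B_X$ is locally connected. The same holds for Schottky space of any genus $g\geq 2$.*

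So these Bers compactifications are not closed balls, and no non-empty open subset of their boundary is a manifold. By [Mi], the hypothesis on $\xi$ cannot be dropped.

### Method

One step resembles the device behind Ohshika's counterexample to Thurston's "broken windows only" theorem [Oh]. Ohshika composes a right twist and a left twist along two disjoint annuli. The twists cancel in a cover where the annuli become parallel, but they do not cancel in the whole group.

We apply opposite twists to two curves on a twice-punctured torus that become parallel when a puncture is filled in. Because the twists cancel after filling, they carry a transverse curve $d_1$ to a *disjoint* curve $d_2$, so both curves can be pinched at once. The twists do not cancel in the plumbing coordinates. As a result, the loci where $d_1$ and $d_2$ are elliptic cross at an angle in a one-dimensional slice, and they enclose a discrete group (§5). Iterated twisting then produces infinitely many such enclosures accumulating at one point (§6). No theorem of [Oh] is needed, and there is no wrapping.

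Two ideas are borrowed. Bromberg [Br] observed that a bounded component in a twist-invariant slice destroys local connectivity. The description of iterated twists by Dehn filling goes back to Kerckhoff–Thurston [KT] and Bonahon–Otal [BO].

## 2. Setting and quoted results

Write
$$U(z)=\begin{pmatrix}1&z\\0&1\end{pmatrix},\qquad L(z)=\begin{pmatrix}1&0\\z&1\end{pmatrix},\qquad a=U(2),\qquad b=L(-2).$$
The elements $a,b$ generate the congruence subgroup $\Gamma(2)\subset\mathrm{PSL}_2\mathbb Z$.

Let $(M,P)$ be an oriented pared manifold [CM]. Its *free sides* are the components of $\partial M-P$. A *structure* on $(M,P)$ is a geometrically finite hyperbolic manifold $N$ with an orientation-preserving homeomorphism from $M-P$ to the union of $N$ and its conformal boundary. Its parabolic elements are exactly the non-trivial elements conjugate into $P$. For a multicurve $Q$ in the free sides, $P\cup Q$ denotes $P$ together with annular neighbourhoods of the curves of $Q$.

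Fix a non-empty union $\Sigma$ of free sides, none of them a pair of pants. Fix also a marked conformal structure $X$ on the other free sides, if there are any. For a multicurve $Q\subset\Sigma$, define
$$B(Q)=\{\text{holonomies of structures on }(M,P\cup Q)\text{ that induce }X\}\subset AH(M).$$
Put $B=B(\emptyset)$ and $\partial B=\overline B-B$. A *maximal cusp* is a point of $B(Q)$ where $Q$ is a pants decomposition of $\Sigma$.

**Main Theorem.** *Suppose that some component of $\Sigma$ has $\xi\ge2$. Then every maximal cusp is a limit of points $\sigma\in\partial B$ with the following two properties.*

1. *No set $K$ with $\partial B\subset K\subset AH(M)$ is locally connected at $\sigma$.*
2. *Every sufficiently small neighbourhood of $\sigma$ meets $B$ in a set with infinitely many components.*

We use the standard fact that $AH(M)$ is locally compact and metrizable, and the following three results.

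**Hyperbolization and rigidity** (Thurston, Marden; see [CM, Ch. 7]). A pair $(M,P)$ admits a structure if and only if it is pared. If all free sides are pairs of pants, the holonomy is unique up to conjugacy. Reversing the orientation replaces the holonomy by its complex conjugate.

**Shimizu's lemma.** If a discrete group contains $U(\lambda)$ with $\lambda\neq0$, and an element with lower left entry $\gamma\ne0$, then $|\lambda\gamma|\ge1$. The same holds for $L(\lambda)$ and upper right entries.

**Filling theorem** ([FPS, Theorem 1.3]; see also [BO] and [Br, Theorem 2.5]). Let $\hat N=\mathbb H^3/\hat\Gamma$ be geometrically finite, possibly with rank-one cusps. Choose slopes on some of its rank-two cusps. If all the slopes are long enough, the Dehn filled manifold has a geometrically finite hyperbolic metric with the same remaining parabolic locus and the same conformal boundary. As all the slope lengths tend to infinity, the induced homomorphisms $\beta:\hat\Gamma\to\mathrm{PSL}_2\mathbb C$, suitably conjugated, converge to the inclusion, and their images converge geometrically to $\hat\Gamma$.

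In [FPS] the convergence is given in a stronger form, by $J$-bilipschitz inclusions of $\epsilon$-thick parts with $J\to1$ and $\epsilon\to0$.

We also need a standard consequence of Jørgensen's inequality.

**Lemma 1.** *Let $\rho_i$ be a convergent sequence of discrete faithful representations of $\pi_1M$. The group of all limits $\lim\rho_i(\gamma_i)$, with $\gamma_i\in\pi_1M$, is discrete and torsion-free.*

*Proof.* Suppose that $\rho_i(\gamma_i)\to1$ with $\gamma_i\ne1$ along a subsequence. Let $g$ be one of finitely many generators of $\pi_1M$. By Jørgensen's inequality, $\langle\rho_i(\gamma_i),\rho_i(g)\rangle$ is eventually elementary. Being discrete and torsion-free, it is then abelian. So $\gamma_i$ is eventually central, which is impossible.

Hence some open neighbourhood of $1$ meets $\rho_i(\pi_1M)$ trivially for all large $i$. This gives discreteness. If $(\lim\rho_i(\gamma_i))^k=1$ with $k\geq1$, then eventually $\gamma_i^k=1$, and so $\gamma_i=1$. ∎

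## 3. Iterated twists

### Complex powers and periods

Suppose that $A\in\mathrm{PSL}_2\mathbb C$ has $\operatorname{Re}\operatorname{tr}^2A>0$. Lift $A$ to the matrix whose trace has positive real part, and let $\log A$ be the principal logarithm of this lift. It is traceless and depends continuously on $A$. For $s\in\mathbb C$ put
$$A^s=\exp(s\log A).$$

Let $\pm\ell$ be the eigenvalues of $\log A$. We call $w=\pm\pi i/\ell$ the *periods* of $A$. As an unordered pair in $\hat{\mathbb C}$, they depend continuously on $A$. They equal $\infty$ exactly when $A$ is parabolic or trivial. For a finite period $w$,
$$A^{s+w}=A^s\ \text{ in }\mathrm{PSL}_2\mathbb C,\qquad \operatorname{tr}^2A=4\cos^2(\pi/w).\tag{1}$$

### The twisting construction

Let $F$ be a compact surface with $\xi(F)\geq 1$. Let $C$ be a pants decomposition of $F$, and let $Q$ be a possibly empty multicurve. The *block* $[C,Q]$ is the pair
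$$\big(F\times[0,1],\ (\partial F\times[0,1])\cup (C\times0)\cup (Q\times1)\big).$$
It is pared exactly when $C$ and $Q$ have no curve in common.

**Proposition 2.** *Let $C$ be a pants decomposition of $\Sigma$, and let $\rho_0\in B(C)$. Let $Q\subset\Sigma$ be a multicurve, possibly empty, with no curve in common with $C$. For each $c\in C$ let $T_c$ be a Dehn twist about $c$, of either handedness. For $n\in\mathbb Z^C$ put $T^n=\prod T_c^{n_c}$.*

*For $\min|n_c|$ large there are $\rho_n\in B(T^{-n}Q)$ such that the following hold as $\min|n_c|\to\infty$.*

*(a) $\rho_n\to\rho_0$.*

*(b) For each component $F$ of $\Sigma$, the representations $\rho_n|_{\pi_1F}\circ T^{-n}$ converge, up to conjugacy, to the holonomy of a structure on the block $[C\cap F,Q\cap F]$.*

*(c) For each $c\in C$ there are a non-real number $t_c$ and periods $w_c(n)$ of $\rho_n(c)$ with $w_c(n)-n_c\to t_c$.*

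*Proof.* **Gluing.** Let $N_0$ be the structure with holonomy $\rho_0$. Attach a collar to form $M'=M\cup(\Sigma\times[0,1])\cong M$. For each component of $\Sigma$, choose a structure on the corresponding block.

A thrice-punctured sphere in a conformal boundary faces a totally geodesic thrice-punctured sphere in the boundary of the convex core. Remove from $N_0$ the ends beyond the geodesic surfaces facing $\Sigma-C$. Remove from the blocks the ends beyond the geodesic surfaces facing $(\Sigma-C)\times0$. Glue corresponding surfaces by the isometries that respect the markings. (If $N_0$ is Fuchsian, its remaining part may be a single surface. In that case we glue the two adjoining block faces directly to each other.)

The resulting hyperbolic manifold $\hat N$ is complete. Indeed, in each affected rank-one cusp of each piece, take the horospherical annulus of one fixed small circumference. These annuli match along the gluing surfaces, and around each $c\in C$ they close up to a torus.

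The union of the convex cores of the pieces is convex and has finite volume, so $\hat N$ is geometrically finite. Topologically, $\hat N$ is the interior of $M'-(C\times0)$. Its parabolic locus consists of $P$ (extended over $\partial\Sigma\times[0,1]$), the curves $Q\times1$, and the new tori. Its conformal structure on the free sides outside $\Sigma$ is still $X$. Its holonomy restricts to $\rho_0$ on $\pi_1(M-C)=\pi_1M$, and to the block holonomy on each $\pi_1(F\times1)$.

**Filling.** Twisting along the annuli $c\times(0,1]$ gives a homeomorphism $\Phi_n$ of $M'-(C\times0)$ that is the identity on $M-C$ and equals $T^{-n}$ on $\Sigma\times1$. With the meridian $m_c$ suitably oriented, $\Phi_n$ takes the slope $m_c+n_cc$ to $m_c$. So $\Phi_n$ identifies the filling along these slopes with $M'\cong M$.

The filling theorem now gives a structure on $(M,P\cup T^{-n}Q)$ that induces $X$. Let $\rho_n$ be its holonomy. The filling homomorphism $\beta_n$ restricts to $\rho_n$ on $\pi_1(M-C)$, and to a conjugate of $\rho_n\circ T^{-n}$ on $\pi_1(F\times1)$. This proves (a) and (b).

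**Periods.** Fix $c$, and put $A=\rho_0(c)$ and $A_n=\rho_n(c)$. The corresponding cusp subgroup of $\hat\Gamma$ is generated by $A$ and the holonomy $A^t$ of $m_c$, where $t\notin\mathbb R$. We have
$$A_n\to A,\qquad A_n^{-n_c}=\beta_n(m_c)\to A^t.$$
The matrices $\log\beta_n(m_c)$ and $\log A_n\neq0$ are traceless and commute. Hence $\log\beta_n(m_c)=t_n\log A_n$ with $t_n\to t$. It follows that $A_n^{n_c+t_n}=1$. Thus $A_n$ is not parabolic, and
$$n_c+t_n=k_nw_n$$
for a period $w_n$ of $A_n$ and an integer $k_n\ge1$.

Suppose that $k_n\ge2$ along a sequence with $\min|n_c|\to\infty$. Choose integers $l_n$ so that $s_n=\lfloor k_n/2\rfloor w_n-l_n$ has real part in $[0,1)$. After passing to a subsequence, $s_n\to s$ with $\operatorname{Im}s/\operatorname{Im}t\in[\frac13,\frac12]$. By (1),
$$A_n^{-l_n}=A_n^{s_n}\to A^s.$$
Geometric convergence gives $A^s\in\hat\Gamma$, so $s\in\mathbb Z+t\mathbb Z$. This is a contradiction. Hence $k_n=1$ eventually, which proves (c). ∎

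Taking $Q=\emptyset$ shows that every maximal cusp lies in $\overline B$. It has parabolics not conjugate into $P$, so **every maximal cusp lies in $\partial B$**.

## 4. Two families of representations

We describe two surfaces $F$ with $\xi(F)=2$. Each comes with two pants decompositions $C=\{c_1,c_2\}$ and $D=\{d_1,d_2\}$, a constant $h$, and representations $\mu_z$ of $H=\pi_1F$ for $z=(z_1,z_2)\in\mathbb C^2$. The parameters are plumbing coordinates [Kr], and the first family is the one studied by Series [Se]. The second family is needed only for surfaces of genus zero.

**The twice-punctured torus ($h=2$).** Let $F$ be the double of a pair of pants along two of its boundary curves $c_1,c_2$. Then $H$ is free on $c_1,c_2,e$. The two pants groups are $\langle c_1,c_2\rangle$ and $\langle c_1,ec_2e^{-1}\rangle$, and the peripheral classes are $c_1c_2$ and $c_1ec_2e^{-1}$. Put
$$d_1=e,\qquad d_2=c_1ec_2,$$
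$$\mu_z(c_1)=a,\qquad\mu_z(c_2)=b,\qquad\mu_z(e)=U(z_1)L(z_2).$$
Let $T_1,T_2$ be the Dehn twists that fix $c_1,c_2$ and send $e$ to $c_1e$ and $ec_2^{-1}$ respectively. Then $d_2=T_1T_2^{-1}(d_1)$.

**The five-punctured sphere ($h=1$).** Here $H$ is free on $x_1,\dots,x_4$, with peripheral classes $x_i$ and $x_1x_2x_3x_4$. Put
$$c_1=x_1x_2,\qquad c_2=x_3x_4,\qquad d_1=x_2x_3,\qquad d_2=x_1x_4.$$
The pants groups of $F-C$ are $\langle x_1,x_2\rangle$, $\langle c_1,c_2\rangle$ and $\langle x_3,x_4\rangle$. Let $G(u)=U(u)b^{-1}U(-u)$ and $G'(v)=L(-v)a^{-1}L(v)$, and define
$$\mu_z:(x_1,x_2,x_3,x_4)\mapsto\big(G(z_1+1),\,G(z_1),\,G'(z_2),\,G'(z_2-1)\big).$$
Since $G(1)=G'(-1)=ab$ in $\mathrm{PSL}_2\mathbb C$, we again have $\mu_z(c_1)=a$ and $\mu_z(c_2)=b$. Let $T_1$ be the Dehn twist that conjugates $x_1,x_2$ by $c_1$, and let $T_2$ conjugate $x_3,x_4$ by $c_2$.

In both cases $D$ is a pants decomposition. To see this, consider the automorphisms
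$$(c_1,c_2,e)\mapsto(e^{-1},c_1ec_2,c_2),\qquad (x_1,x_2,x_3,x_4)\mapsto(x_1,x_4,x_4^{-1}x_2x_4,x_4^{-1}x_3x_4).$$
They permute the peripheral classes, so they are induced by homeomorphisms, and they carry $C$ to $D$. Abelianizing shows that $C$ and $D$ have no curve in common.

**Lemma 3.** *Let $\rho:H\to\mathrm{PSL}_2\mathbb C$ send each pants group of $F-C$ to a non-abelian group, with all three boundary classes parabolic. Then $\rho$ is conjugate to $\mu_z$ for a unique $z$. This parameter depends continuously on the conjugacy class of $\rho$.*

*Proof.* Two non-commuting parabolics are conjugate to a pair $(U(2),L(\lambda))$ with $\lambda\ne0$. Their product has trace $2+2\lambda$, so it is parabolic only when $\lambda=-2$. We may therefore normalize so that $\rho(c_1,c_2)=(a,b)$. The centralizers of $a$ and $b$ are $U(\mathbb C)$ and $L(\mathbb C)$.

For $h=2$, apply the same observation to the pair $(c_1,ec_2e^{-1})$. It gives $\rho(e)b\rho(e)^{-1}=U(z_1)bU(-z_1)$ for some $z_1$. Hence $\rho(e)=U(z_1)L(z_2)$ for some $z_2$.

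For $h=1$, apply it to the pairs $(c_1,x_2^{-1})$ and $(x_3^{-1},c_2)$. This gives $\rho(x_2)=G(z_1)$ and $\rho(x_3)=G'(z_2)$, so $\rho=\mu_z$.

The normalizing conjugation is unique and varies continuously, because it sends the fixed points of $\rho(c_1),\rho(c_2),\rho(c_1c_2)$ to $\infty,0,1$. For $h=2$, the points $z_1$ and $-1/z_2$ are $\mu_z(e)(0)$ and $\mu_z(e)^{-1}(\infty)$. For $h=1$, they are the fixed points of $\mu_z(x_2)$ and $\mu_z(x_3)$. Uniqueness and continuity follow. ∎

### Complex twists

Let $\rho$ be any representation of $H$ with $\operatorname{Re}\operatorname{tr}^2\rho(c_j)>0$ for $j=1,2$. For $s\in\mathbb C^2$ define a representation $\rho^s$ as follows.

- If $h=2$, keep $\rho(c_1)$ and $\rho(c_2)$, and replace $\rho(e)$ by $\rho(c_1)^{s_1}\rho(e)\rho(c_2)^{-s_2}$.
- If $h=1$, conjugate $\rho(x_1),\rho(x_2)$ by $\rho(c_1)^{s_1}$, and conjugate $\rho(x_3),\rho(x_4)$ by $\rho(c_2)^{s_2}$.

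Then $\rho^s$ is continuous in $(\rho,s)$. We have $\mu_z^s=\mu_{z+2s}$, and $\rho^n=\rho\circ T^n$ for $n\in\mathbb Z^2$.

**Lemma 4.** *Let $\rho_i\to\mu_z$ be representations of $H$. Let $w_i\in\mathbb C^2$ be a pair of periods of $\rho_i(c_1)$ and $\rho_i(c_2)$, and let $n_i\in\mathbb Z^2$. If $w_i-n_i\to s$, then $\rho_i\circ T^{-n_i}\to\mu_{z+2s}$.*

*Proof.* By (1), $\rho_i\circ T^{-n_i}=\rho_i^{-n_i}=\rho_i^{w_i-n_i}$. This converges to $\mu_z^s$. ∎

### Forbidden parameters

Put
$$\mathcal G=\{z\in\mathbb C^2:\mu_z(H)\text{ is discrete and torsion-free}\},$$
$$f_1(z)=z_1z_2,\qquad f_2(z)=(z_1+h)(z_2-h).$$
For the matrices given above,
$$\operatorname{tr}\mu_z(d_j)=\begin{cases}2+f_j&(h=2),\\ 2-4(1+f_j)^2&(h=1).\end{cases}\tag{2}$$

For $h=2$ this follows from $\mu_z(d_2)=U(z_1+2)L(z_2-2)$. For $h=1$, conjugation by $L(z_2)$ takes the two factors of $\mu_z(d_1)$ to
$$gL(2)g^{-1}\quad\text{and}\quad U(-2),\qquad\text{where } g=L(z_2)U(z_1).\tag{3}$$
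The first matrix has trace $2$ and lower left entry $2(1+f_1)^2$, which gives (2) for $d_1$. For $d_2$, replace $z$ by $(z_1+1,z_2-1)$.

**Lemma 5.** *We have $z\notin\mathcal G$ in each of the following cases, where $j\in\{1,2\}$.*

*(i) $\operatorname{Im}z_1=1/6$.*

*(ii) $f_j(z)\in(-2h,0)$, and $f_j(z)\ne-1$ if $h=1$.*

*(iii) $h=1$ and $0<|1+f_j(z)|<1/2$.*

*Proof.* (i) The group $\mu_z(H)$ contains $a$ and $U(z_1)bU(-z_1)$, so it contains $U(z_1)\Gamma(2)U(-z_1)$. For integers $r,q$, the group $\Gamma(2)$ contains
$$\begin{pmatrix}1-2rq&2r^2\\-2q^2&1+2rq\end{pmatrix}.$$
The conjugate of this matrix by $U(z_1)$ has upper right entry $2(r+qz_1)^2$. Choose $q\in\{1,2\}$ and $r$ with $|r+q\operatorname{Re}z_1|\le1/3$. Then
$$0<4|r+qz_1|^2\le 8/9.$$
Since $b=L(-2)$ also lies in $\mu_z(H)$, Shimizu's lemma shows that the group is not discrete.

(ii) By (2), $\mu_z(d_j)$ is elliptic.

(iii) Apply Shimizu's lemma to the pair (3), or to its analogue for $d_2$. ∎

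## 5. A trapped cusp

Call $(\zeta,y)\in\mathbb C^2$ *trapped* if there is a bounded open set $\Delta\subset\mathbb C$ with
$$\zeta\in\Delta,\qquad(\partial\Delta\times\{y\})\cap\mathcal G=\emptyset.$$
Since $\mu_{\bar z}=\overline{\mu_z}$, this property is invariant under complex conjugation.

Let $Q$ be a pants decomposition of $F$ with no curve in common with $C$. By rigidity and Lemma 3, the holonomy of the block $[C,Q]$ has a well-defined parameter $z$ for each orientation. The two parameters are complex conjugates.

**Proposition 6.** *In each of the two families, there is a pants decomposition $Q$, with no curve in common with $C$, such that the parameters of $[C,Q]$ are trapped.*

*Proof.* **Step 1: the block $[C,D]$.** At its parameter, $\mu_z$ is faithful and both $\mu_z(d_j)$ are parabolic. By (2), either $f_j\in\{0,-2h\}$, or $h=1$ and $f_j=-1$. Faithfulness leaves only $f_j=-2h$:

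- If $h=2$ and $f_j=0$, then $\mu_z(d_j)$ commutes with $a$ or $b$.
- If $h=1$ and $f_j=0$, then some $\mu_z(x_i)$ equals $a^{-1}$ or $b^{-1}$.
- If $h=1$ and $f_j=-1$, then the two factors of $\mu_z(d_j)$ commute, by (3).

The equations $f_1=f_2=-2h$ give $z_2=z_1+h$ and $z_1^2+hz_1+2h=0$. So, for a suitable orientation, the parameter is
$$z^*=\Big(\frac{-h+i\eta}{2},\ \frac{h+i\eta}{2}\Big),\qquad\eta=\sqrt{8h-h^2}\geq\sqrt7.$$

**Step 2: nearby cusps.** Apply Proposition 2 to the pared manifold $[C,\emptyset]$ with $\Sigma=F\times1$. Take $D$ as the pinched pants decomposition and $C$ as the multicurve to be twisted. Use the exponents $(\varepsilon_1N,\varepsilon_2N)$, where $N\to+\infty$ and the signs $\varepsilon_j=\pm1$ will be chosen below.

We obtain structures on blocks $[C,Q_N]$, where each $Q_N$ is a pants decomposition. These blocks are pared, so $Q_N$ has no curve in common with $C$. By Proposition 2(a) and Lemma 3, their parameters $z_N=(\zeta_N,y_N)$ tend to $z^*$. By Proposition 2(c), $\mu_{z_N}(d_j)$ has a period
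$$w_j=\varepsilon_jN+t_j+o(1),$$
where $t_j$ is non-real and does not depend on the signs.

Put $u_j=f_j(z_N)+2h$, so that $u_j\to0$. The trace in (2) tends to $-2$, so by (1) it equals $-2\cos(\pi/w_j)$. Solving for $u_j$ gives
$$u_j=h\Big(1-\cos\frac{\pi h}{2w_j}\Big)=\frac{\kappa}{N^2}-\frac{2\kappa\varepsilon_jt_j}{N^3}+o(N^{-3}),\qquad\kappa=\frac{\pi^2h^3}{8}.\tag{4}$$
Since $\operatorname{Im}t_j\ne0$, we can choose the signs so that, for large $N$,
$$\operatorname{Im}u_1<0<\operatorname{Im}u_2.\tag{5}$$

**Step 3: the triangle.** In the complex $x$-plane, consider the real lines
$$\Lambda_j=\{x:\operatorname{Im}f_j(x,y_N)=0\}.$$
The line $\Lambda_1$ passes through $0$ with direction $1/y_N$. The line $\Lambda_2$ passes through $-h$ with direction $1/(y_N-h)$. As $y_N$ has a non-real limit, the angle between these lines stays bounded away from $0$ and $\pi$.

By (4), $\zeta_N$ lies within $O(N^{-3})$ of both lines. Their intersection point $\alpha_N$ therefore satisfies $\alpha_N-\zeta_N=O(N^{-3})$. The numbers $f_j(\alpha_N,y_N)$ are real, and (4) gives
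$$f_j(\alpha_N,y_N)=-2h+\kappa N^{-2}+O(N^{-3}).$$
Fix $N$ so large that (5) holds, both of these numbers lie in $(-2h,0)$, and $\alpha_N$ and $\zeta_N$ have imaginary part greater than $1$.

The functions $f_1(\cdot,y_N)$ and $f_2(\cdot,y_N)$ are affine, and they vanish at $0$ and $-h$ respectively. Hence
$$f_1\in(-2h,0)\text{ on the segment }(0,\alpha_N],\qquad f_2\in(-2h,0)\text{ on the segment }(-h,\alpha_N].\tag{6}$$

Since $\operatorname{Im}f_1(-h,y_N)<0<\operatorname{Im}f_2(0,y_N)$, the open triangle with vertices $0,-h,\alpha_N$ is
$$\{x:\ \operatorname{Im}x>0,\ \ \operatorname{Im}f_1(x,y_N)<0<\operatorname{Im}f_2(x,y_N)\}.$$
Let $\Delta_0$ be its part above the line $\operatorname{Im}x=1/6$. By (5), $\zeta_N\in\Delta_0$.

If $h=2$, take $\Delta=\Delta_0$. Lemma 5(i) excludes its base from $\mathcal G$. Lemma 5(ii) and (6) exclude its other two sides.

If $h=1$, let $\Delta$ be the union of $\Delta_0$ and the two open discs $\{x:|1+f_j(x,y_N)|<1/4\}$. A point of $\partial\Delta$ lies either on one of the two circles, where Lemma 5(iii) applies, or on $\partial\Delta_0$ outside both discs, where (i) or (ii) applies.

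In both cases $z_N$ is trapped, and we take $Q=Q_N$. ∎

## 6. Proof of the Main Theorem

**Step 1: reduction.** A surface with $\xi\ge2$ contains an essential two-holed torus if its genus is positive, and an essential five-holed sphere otherwise. So $\Sigma$ has a pants decomposition $R\cup C$, with $C=\{c_1,c_2\}$, such that $C$ lies in one component $F$ of $\Sigma-R$ and $(F,C)$ is one of the two models of §4. Call such a decomposition *standard*.

Suppose we are given a maximal cusp in $B(Q_0)$. Apply high powers of pseudo-Anosov maps on the components of $\Sigma$ to obtain a standard decomposition with no curve in common with $Q_0$. Its images under Dehn twists are again standard. By Proposition 2(a), the given cusp is a limit of maximal cusps whose decompositions are standard.

It therefore suffices to find $\sigma$ in an arbitrary neighbourhood of a maximal cusp $\rho_0\in B(R\cup C)$, where $R\cup C$ is standard.

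**Step 2: a double sequence of cusps.** Restrict representations to $H=\pi_1F$ through the map $H\to\pi_1M$, which need not be injective. The pants groups of $F-C$ do inject, by the loop theorem, since their boundary curves are non-trivial in $M$. So Lemma 3 applies, and we may assume that
$$\rho_0|_H=\mu_{z^0}$$
for some $z^0\in\mathbb C^2$.

Let $Q\subset F$ be given by Proposition 6. Apply Proposition 2 to the pared manifold $(M,P\cup R)$, its free side $F$, the multicurves $C$ and $Q$, and the twists $T_1,T_2$. We obtain maximal cusps
$$\rho_{n,k}\in B\big(R\cup T_1^{-n}T_2^{-k}Q\big)\subset\partial B.$$
As $\min(n,k)\to\infty$ they converge to $\rho_0$, and suitable periods of $\rho_{n,k}(c_1)$ and $\rho_{n,k}(c_2)$ satisfy
$$(w_1-n,\ w_2-k)\to t=(t_1,t_2).\tag{7}$$

By Lemma 4, $\rho_{n,k}|_H\circ T_1^{-n}T_2^{-k}\to\mu_{z^0+2t}$. By Proposition 2(b) and Lemma 3, $z^0+2t$ is a parameter of the block $[C,Q]$, so it is trapped. Hence there is a bounded open set $E\subset\mathbb C$ with $t_1\in E$ such that
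$$z^0+2(s,t_2)\notin\mathcal G\quad\text{for all }s\in\partial E.\tag{8}$$

**Step 3: a barrier in $AH(M)$.** We claim that there are an open neighbourhood $W$ of $\rho_0$ in $AH(M)$, on which the periods of $c_1$ and $c_2$ are defined, and a number $\delta>0$, with the following property.

> $(*)$ There are no $\rho\in W$, periods $w_j$ of $\rho(c_j)$, and integers $n,k$ such that $w_1-n\in\partial E$ and $|w_2-k-t_2|<\delta$.

Suppose not. Since $\partial E$ is compact, there are discrete faithful representations $\rho_i\to\rho_0$, pairs of periods $w_i$, and $n_i\in\mathbb Z^2$ with $w_i-n_i\to(s,t_2)$ for some $s\in\partial E$. By Lemma 4,
$$\rho_i|_H\circ T^{-n_i}\to\mu_{z^0+2(s,t_2)}.$$
Each element in the image of this limit is a limit of elements of $\rho_i(\pi_1M)$. By Lemma 1, the image is discrete and torsion-free. This contradicts (8) and proves the claim.

We may take $W$ as small as we like.

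**Step 4: the point $\sigma$.** Let $W_0\subset W$ be a compact neighbourhood of $\rho_0$. By Step 2, we can fix $k$ so large that, for all $n\ge k$, the representation $\rho_{n,k}$ lies in $W_0$ and its periods in (7) satisfy
$$w_1-n\in E,\qquad|w_2-k-t_2|\le\delta/2.$$
Define
$$V=\{\rho\in W:\ \rho(c_2)\text{ has a period }w\text{ with }|w-k-t_2|<\delta\},$$
$$V_n=\{\rho\in V:\ \rho(c_1)\text{ has a period in }n+E\}.$$
These sets are open, because periods vary continuously. By $(*)$, replacing $E$ by $\overline E$ does not change $V_n$. So **$V_n$ is both open and closed in $V$**. It contains $\rho_{n,k}$ for every $n\geq k$.

Let $\sigma\in W_0$ be a subsequential limit of $\rho_{n,k}$ as $n\to\infty$, with $k$ fixed. Then $\sigma\in V\cap\overline B$. The periods of $\rho_{n,k}(c_1)$ tend to infinity, so $\sigma(c_1)$ is parabolic. Hence $\sigma\in\partial B$, and $\sigma$ lies in no $V_n$.

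To prove property 1, let $\partial B\subset K\subset AH(M)$. Any neighbourhood of $\sigma$ in $K$ contains some $\rho_{n,k}$ with $n\geq k$. If the neighbourhood lies in $V$, then $V_n$ separates that point from $\sigma$. So no neighbourhood of $\sigma$ in $K$ that lies in $V$ is connected.

To prove property 2, let $V'\subset V$ be a neighbourhood of $\sigma$ in $AH(M)$. Its interior contains $\rho_{n,k}\in\overline B$ for infinitely many $n$. So $V'\cap B$ meets infinitely many of the sets $V_n$. A component of $V'\cap B$ that meets $V_n$ is contained in $V_n$. Since $E$ is bounded, each representation lies in only finitely many $V_n$. Therefore $V'\cap B$ has infinitely many components. ∎

The theorem makes no claim at the maximal cusp $\rho_0$ itself. It is therefore consistent with the local connectivity at rigid points proved in [BBCM, BBCLM].

## 7. Proofs of Theorems A and B

*Proof of Theorem A.* As usual, the interior of $AH(M)$ is taken among the representations that are parabolic on the rank-two abelian subgroups. Fix a component of it. After replacing $M$ by a homotopy equivalent oriented manifold, this component is the set $B$ of §2, where $P$ is the union of the boundary tori and $\Sigma=\partial M-P$ [CM, Ch. 7]. The Euler characteristic is unchanged, so $\Sigma$ is non-empty. Each of its components has $\xi\ge3$.

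It remains to recall the known fact that a maximal cusp exists. The doubly incompressible measured laminations form a non-empty open subset of $\mathcal{ML}(\Sigma)$ [Le], and weighted multicurves are dense. So some multicurve has positive intersection number with the boundary of every essential disc and annulus in $M$. Extend it to a pants decomposition $Q$. By the loop and annulus theorems, $(M,P\cup Q)$ is pared. By hyperbolization, $B(Q)\ne\emptyset$.

Now apply the Main Theorem with $K=AH(M)$, $K=\overline B$ and $K=\partial B$. ∎

*Proof of Theorem B.* Regard $S$ as a compact surface. Take $M=S\times[0,1]$, $P=\partial S\times[0,1]$ and $\Sigma=S\times1$, with the conformal structure $X$ on $S\times0$. Then $B=B_X$. The holonomy map identifies the closure of $B_X$ in the space of quadratic differentials with its closure in $AH(M)$.

Maximal cusps are dense in $\partial B_X$ by McMullen [Mc1]. By the Main Theorem, each of them is a limit of points with the required properties, so those points are dense too.

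For Schottky space, take $M$ to be a handlebody, $P=\emptyset$ and $\Sigma=\partial M$. Maximal cusps are dense in the boundary of Schottky space [CCHS], and the same argument applies. ∎

## References

- **[AC]** J. Anderson, R. Canary, *Algebraic limits of Kleinian groups which rearrange the pages of a book*, Invent. Math. 126 (1996).
- **[AL]** J. Anderson, C. Lecuire, *Strong convergence of Kleinian groups: the cracked eggshell*, arXiv:1003.1843.
- **[BBCM]** J. Brock, K. Bromberg, R. Canary, Y. Minsky, *Local topology in deformation spaces of hyperbolic 3-manifolds*, arXiv:0911.1432.
- **[BBCLM]** J. Brock, K. Bromberg, R. Canary, C. Lecuire, Y. Minsky, *Local topology in deformation spaces of hyperbolic 3-manifolds II*, arXiv:1709.02825.
- **[BH]** K. Bromberg, J. Holt, *Self-bumping of deformation spaces of hyperbolic 3-manifolds*, J. Differential Geom. 57 (2001).
- **[BO]** F. Bonahon, J.-P. Otal, *Variétés hyperboliques à géodésiques arbitrairement courtes*, Bull. London Math. Soc. 20 (1988).
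- **[Br]** K. Bromberg, *The space of Kleinian punctured torus groups is not locally connected*, Duke Math. J. 156 (2011); arXiv:0901.4306.
- **[Ca]** R. Canary, *Introductory bumponomics: the topology of deformation spaces of hyperbolic 3-manifolds*, arXiv:1001.2080.
- **[CCHS]** R. Canary, M. Culler, S. Hersonsky, P. Shalen, *Approximation by maximal cusps in boundaries of deformation spaces of Kleinian groups*, J. Differential Geom. 64 (2003).
- **[CM]** R. Canary, D. McCullough, *Homotopy equivalences of 3-manifolds and deformation theory of Kleinian groups*, Mem. Amer. Math. Soc. 172 (2004).
- **[FPS]** D. Futer, J. Purcell, S. Schleimer, *Effective drilling and filling of tame hyperbolic 3-manifolds*, Comment. Math. Helv. 97 (2022); arXiv:2104.09983.
- **[Kr]** I. Kra, *Horocyclic coordinates for Riemann surfaces and moduli spaces I*, J. Amer. Math. Soc. 3 (1990).
- **[KT]** S. Kerckhoff, W. Thurston, *Non-continuity of the action of the modular group at Bers' boundary of Teichmüller space*, Invent. Math. 100 (1990).
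- **[Le]** C. Lecuire, *An extension of the Masur domain*, in Spaces of Kleinian Groups, London Math. Soc. Lecture Note Ser. 329 (2006).
- **[Ma1]** A. Magid, *Examples of relative deformation spaces that are not locally connected*, arXiv:0804.2073.
- **[Ma2]** A. Magid, *Deformation spaces of Kleinian surface groups are not locally connected*, Geom. Topol. 16 (2012).
- **[Mc1]** C. McMullen, *Cusps are dense*, Ann. of Math. 133 (1991).
- **[Mc2]** C. McMullen, *Complex earthquakes and Teichmüller theory*, J. Amer. Math. Soc. 11 (1998).
- **[Mi]** Y. Minsky, *The classification of punctured-torus groups*, Ann. of Math. 149 (1999).
- **[Oh]** K. Ohshika, *Thurston's broken windows only theorem revisited*, arXiv:2306.10254.
- **[Se]** C. Series, *The Maskit embedding of the twice punctured torus*, Geom. Topol. 14 (2010).
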